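\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1.15in]{geometry}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Lie}{Lie}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}

\begin{document}

\title[Non-Einstein local maxima of the Yamabe constant]{Local maxima of the Yamabe constant need not be Einstein}
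\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n\geq4$ there are closed manifolds on which the Yamabe constant has a positive local maximum at a conformal class containing no Einstein metric. This gives a negative answer to the long-standing question whether a Yamabe metric of locally maximal scalar curvature is Einstein. The examples are products of a spherical space form with a surface of large genus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Local maxima of the Yamabe constant}

On a closed connected manifold $M$ of dimension $n\geq3$, associate with a metric $g$ of scalar curvature $S_g$ and a function $u\not\equiv0$ the quantities
\[
I(g,u)=\int_M\bigl(a|du|^2+S_gu^2\bigr)\,dv_g,\qquad
V(g,u)=\int_M|u|^p\,dv_g,\qquad
J=\frac{I}{V^{2/p}},
\]
where $a=\frac{4(n-1)}{n-2}$ and $p=\frac{2n}{n-2}$. The Yamabe constant $Y(g)=\inf_uJ(g,u)$ depends only on the conformal class of $g$. By the work of Yamabe, Trudinger, Aubin and Schoen, it is attained by a positive function $u$, see \cite{LP}. The metric $g_u=u^{4/(n-2)}g$ is then called a Yamabe metric.

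Einstein metrics are the critical points of the normalized total scalar curvature. A classical approach to finding them is to minimize in each conformal class and then to maximize $Y$, see \cite{Besse,Schoen}. When $Y\leq0$ the minimizer is unique up to scale, and every local maximum of $Y$ is conformal to an Einstein metric. When $Y>0$ uniqueness can fail, and this leads to the following problem.

\begin{question}
Suppose that a Yamabe metric of positive scalar curvature locally maximizes the scalar curvature among Yamabe metrics of unit volume. Must it be Einstein?
\end{question}

Anderson \cite{Anderson}, referring to \cite{Besse}, already described this as a long-standing open problem. The answer is positive if the class contains a single Yamabe metric of unit volume \cite{Schoen}, and Anderson \cite[Theorem~1.2]{Anderson} extended this to classes containing at most two. For a class attaining the Yamabe invariant $\sup_gY(g)$, Macbeth \cite{Macbeth} proved an analogue of Nadirashvili's condition for extremal eigenvalues \cite{Nad}: there is a probability measure $\mu$ on the set of minimizers such that
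\begin{equation}\label{eq:balance}
\int u^2\Ric^0_{g_u}\,d\mu(u)=0,
\end{equation}
where the superscript $0$ denotes the trace-free part. She raised two possibilities: that \eqref{eq:balance} forces the Einstein condition by a Bianchi-type argument, or that it has nontrivial solutions. To our knowledge these are the strongest general results on the question.

Our starting point is an idea of Eddaoudi \cite{Edd}, who studied critical metrics for the ratio of the first two eigenvalues of the conformal Laplacian. His Euler--Lagrange equation is also a convex balance of first-variation tensors. He divides the functions involved by the square root $U$ of the sum of their squares, which gives a sphere-valued map $\psi$. By conformal covariance the balance then becomes a harmonic--Einstein equation for $(g_U,\psi)$. If we set
\begin{equation}\label{eq:Upsi}
U^2=\int u^2\,d\mu(u),\qquad \psi(x)=\Bigl(\frac{u(x)}{U(x)}\Bigr)_u\in\Sp,
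\end{equation}
where $\Sp$ is the unit sphere of $L^2(\mu)$, the same device turns \eqref{eq:balance} into
\begin{equation}\label{eq:HE}
\Ric^0_{g_U}=-a\,(\psi^*g_{\Sp})^0 .
\end{equation}
Two features of \eqref{eq:HE} guide this paper. First, its coefficients are controlled by the logarithmic derivatives of the minimizers, however concentrated $\mu$ may be. This will give uniform regularity for maximizers. Second, its sign is opposite to the one in \cite{Edd}. There the sign forces $\Ric_{g_U}\geq0$ and excludes products of a sphere with a surface of higher genus. Here the examples will be finite quotients of just such products.

\subsection{Main result}

Let $n\geq4$ and let $(X,g_X)=\Sp^{n-2}/\Gamma$, where $\Gamma\neq\{1\}$ is a finite group of isometries acting freely on the unit sphere. One may always take $X=\mathbb{RP}^{n-2}$. Let $\Sigma_j$ be the closed orientable surface of genus $j$, and set
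\[
Y_\Gamma=|\Gamma|^{-2/n}\,Y(\Sp^n).
\]

\begin{theorem}\label{thm:main}
For every sufficiently large $j$ there is a smooth metric $b_j$ on $\Sigma_j$ such that $g_j=g_X+b_j$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Y(g)\leq Y(g_j)$ for every $g$ in a $C^\infty$-neighborhood of $g_j$ in the space of all metrics on $X\times\Sigma_j$.
\item $0<Y(g_j)<Y_\Gamma$. As $j\to\infty$, $Y(g_j)\to Y_\Gamma$ and the curvature of $b_j$ tends uniformly to $-1$.
\item The conformal class of $g_j$ contains no Einstein metric.
\end{enumerate}
\end{theorem}

The mechanism can be described informally as follows. The product $X\times\Hy$ is conformal to $(\Sp^n\setminus\Sp^1)/\Gamma$, so it carries a round bubble of energy $Y_\Gamma$ centered at each point of $\Hy$. On a closed quotient, a bubble interacts with its translates and its energy drops slightly. Enlarging the surface weakens this interaction, but moving the curvature away from $-1$ also lowers the energy. In large genus the two effects balance at an interior maximum.

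\subsection{Consequences}

\begin{corollary}\label{cor:question}
The answer to the question above is negative in every dimension $n\geq4$. In dimension four it is negative on manifolds which admit no Einstein metric at all.
\end{corollary}

\begin{corollary}\label{cor:balance}
For the metrics $g_j$ there is a probability measure $\mu$ on the set of minimizers satisfying \eqref{eq:balance} and \eqref{eq:HE}, although no $g_u$ is Einstein. The map $\psi$ is not constant.
\end{corollary}

We do not know whether $g_j$ is a global maximum of $Y$. Thus \cite[Question~1.3]{Macbeth}, on classes attaining the Yamabe invariant, is not decided here. Theorem~\ref{thm:main} does show that no argument using only nearby conformal classes can answer it positively when $n\geq4$. We make no claim in dimension three, nor about Besse's conjecture on the critical point equation, which is a different problem.

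\subsection{Plan of the paper}

Section~\ref{sec:var} contains the variational formulas. In Section~\ref{sec:prod} we prove a sharp upper bound for products of $X$ with a surface and describe their minimizers. In Section~\ref{sec:max} we construct $b_j$ by maximizing among product metrics. In Section~\ref{sec:second} we estimate the second variation in the other directions. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:proof}.

\section{Variational formulas}\label{sec:var}

Throughout, $k=n-2$ and $\Delta=\dive\nabla$. We identify symmetric two-tensors with endomorphisms and write $ge^h=g(e^h\cdot,\cdot)$. When $Y(g)>0$, a minimizer $u$ is called \emph{normalized} if it is positive and
\begin{equation}\label{eq:yamabe}
-a\Delta u+S_gu=n(n-1)u^{p-1}.
\end{equation}
In that case $Y(g)=n(n-1)V(g,u)^{2/n}$.

\subsection{The sphere-valued map of a family}

For a positive function $u$ we write $u=e^{-kv/2}$, so that $g_u=e^{-2v}g$, and we put $E_u=\Ric^0_{g_u}$. The conformal transformation law reads
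\begin{equation}\label{eq:E}
u^2E_u=u^2\bigl(\Ric_g+k\nabla^2v+k\,dv\otimes dv\bigr)^0
=\bigl(u^2\Ric_g+a\,du\otimes du-\nabla^2(u^2)\bigr)^0 .
\end{equation}
Given a measure $\mu$ on a family of functions, define $U$ and $\psi$ by \eqref{eq:Upsi}. Since $|\psi|=1$, on the set $\{U>0\}$ we have
\begin{equation}\label{eq:split}
\int du\otimes du\,d\mu=dU\otimes dU+U^2\,\psi^*g_{\Sp}.
\end{equation}
For a family of positive functions, \eqref{eq:E} and \eqref{eq:split} give
\[
\int u^2E_u\,d\mu=U^2\bigl(E_U+a(\psi^*g_\Sp)^0\bigr).
\]
Hence \eqref{eq:balance} and \eqref{eq:HE} are equivalent. This is the computation of \cite[Section~3.1]{Edd}.

\subsection{First and second variations}

Put $\dive_uh=u^{-2}\dive(u^2h)$. Let $\mathring R$ be the action of the curvature tensor on symmetric two-tensors, with the sign for which $\mathring R(h,h)=(\tr h)^2-|h|^2$ on the unit sphere. The following computation is close to the one for Perelman's functionals in \cite{CHI}.

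\begin{proposition}\label{prop:var}
For $u>0$ and trace-free $h$,
\begin{align}
\frac{d}{dt}\Big|_{t=0}I(ge^{th},u)&=-\int_Mu^2\langle E_u,h\rangle,\label{eq:first}\\
\frac{d^2}{dt^2}\Big|_{t=0}I(ge^{th},u)&=\int_Mu^2\Bigl(-\tfrac12|\nabla h|^2+\mathring R(h,h)+k|h(\nabla v)|^2+|\dive_uh|^2\Bigr).\label{eq:second}
\end{align}
\end{proposition}

\begin{proof}
The metrics $g_t=ge^{th}$ have the same volume element. Put $f=kv$ and
\[
W_t=\Ric_{g_t}+\nabla^2_{g_t}f+\tfrac1k\,df\otimes df.
\]
The variation of the scalar curvature \cite[1.174]{Besse} and \eqref{eq:E} give
\[
\frac d{dt}I(g_t,u)=-\int_Mu^2\tr(g_t^{-1}W_t\,h).
\]
This proves \eqref{eq:first}, and shows that the second derivative at $t=0$ equals
\[
\int_Mu^2\bigl(\tr(W_0h^2)-\langle\dot W_0,h\rangle\bigr).
\]
Let $\Ric_f=\Ric_g+\nabla^2f$. The variations of the Ricci tensor and of the connection \cite[1.174]{Besse} give
\[
\dot W_0=-\tfrac12(\Delta h-\nabla_{\nabla f}h)-\mathring Rh+\tfrac12(\Ric_fh+h\Ric_f)+\operatorname{Sym}\nabla(\dive_uh).
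\]
Integration by parts against $u^2=e^{-f}$ yields \eqref{eq:second}.
\end{proof}

Suppose now that $u$ solves \eqref{eq:yamabe}. For trace-free $h$ and a function $\zeta$, define the quadratic form
\[
\cH_u(h,\zeta)=V(g,u)^{2/p}\,\frac{d^2}{dt^2}\Big|_{t=0}J\bigl(ge^{th},u(1+t\zeta)\bigr),
\]
and write $\cH_u[\cdot,\cdot]$ for its polarization. Thus $\cH_u(h,0)$ is given by \eqref{eq:second}. For a vector field $\xi$ put
\[
\cL\xi=(\Lie_\xi g)^0,\qquad \rho_u(\xi)=\xi(\log u)+\tfrac1p\dive\xi .
\]
Since $g_u$ need not be Einstein, $\cH_u$ is not invariant under infinitesimal diffeomorphisms. The defect is controlled by $E_u$.

\begin{lemma}\label{lem:gauge}
There is a dimensional constant $C$ such that
\[
\bigl|\cH_u[(h,\zeta),(\cL\xi,\rho_u(\xi))]\bigr|\leq C\int_Mu^2|E_u|\bigl(|\xi||\nabla h|+|\nabla\xi||h|\bigr).
\]
\end{lemma}

\begin{proof}
Let $\phi_s$ be the flow of $\xi$ and write $\phi_s^*dv_g=m_s\,dv_g$. The transformations
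\[
(g',u')\longmapsto\bigl(m_s^{-2/n}\phi_s^*g',\ m_s^{1/p}\,u'\circ\phi_s\bigr)
\]
preserve $J$ and the condition $dv_{g'}=dv_g$. In the coordinates $(g',u')=(ge^h,u(1+\zeta))$, their generator at the point $t(h,\zeta)$ is
\[
(\cL\xi,\rho_u(\xi))+t(h_1,\zeta_1)+O(t^2),\qquad
h_1=\Lie_\xi h-\tfrac2n(\dive\xi)h-\tfrac12(h\,\cL\xi+\cL\xi\,h),
\]
for some function $\zeta_1$. The differential of $J$ annihilates the generator, and we differentiate this identity at $t=0$. The term containing $\zeta_1$ vanishes by \eqref{eq:yamabe}. By \eqref{eq:first} we are left with
\[
\cH_u[(h,\zeta),(\cL\xi,\rho_u(\xi))]=\int_Mu^2\langle E_u,h_1\rangle.\qedhere
\]
\end{proof}

\section{Products with a surface}\label{sec:prod}

From now on $k\geq2$. For a metric $b$ of curvature $K$ on a surface $\Sigma$, let $g_b=g_X+b$ on $M=X\times\Sigma$. Its scalar curvature is $k(k-1)+2K$. We regard functions on $\Sigma$ as functions on $M$ and set
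\[
\cY(b)=\inf\{J(g_b,u):u\in H^1(\Sigma)\setminus\{0\}\}\geq Y(g_b).
\]
Such restricted constants were studied by Akutagawa, Florit and Petean \cite{AFP}, and for hyperbolic factors by Henry and Petean \cite{HP}. We shall use that
\[
Y_\Gamma=n(n-1)V_\Gamma^{2/n},\qquad\text{where}\quad V_\Gamma=\frac{\Vol(\Sp^n)}{|\Gamma|}=\frac{2\pi\Vol(X)}{k+1}.
\]
For a function $u=e^{-kv/2}$ on $\Sigma$, put
\[
z=u^{p-2}=e^{-2v},\qquad P_u=|dv|^2+z .
\]
Then \eqref{eq:yamabe} becomes
\begin{equation}\label{eq:v}
\Delta v=\frac k2(P_u-1)+1+z-\frac{K+1}{k+1}.
\end{equation}

Fix $\alpha\in(0,1)$. H\"older norms on a hyperbolic surface $(\Sigma,\gamma)$ are defined by lifting to $\Hy$ and taking the supremum over unit discs. The curvature of $e^{2w}\gamma$ is
\begin{equation}\label{eq:K}
K=-e^{-2w}(1+\Delta_\gamma w).
\end{equation}
Fix $\delta>0$ such that $\|w\|_{C^{3,\alpha}}\leq\delta$ implies $-2\leq K\leq0$. A metric $b=e^{2w}\gamma$ on $\Sigma_j$ is \emph{admissible} if $\gamma$ is hyperbolic, $\sys\gamma\geq1$ and $\|w\|_{C^{3,\alpha}}\leq\delta$. A sequence $b_j=e^{2w_j}\gamma_j$ of admissible metrics is \emph{almost hyperbolic} if
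\[
Y(g_{b_j})>0,\qquad \sys\gamma_j\to\infty,\qquad \|w_j\|_{C^3}\to0 .
\]

\subsection{A sharp upper bound}

We use a test function which depends on the area of geodesic discs. Combining radial test functions with the Gauss--Bonnet formula goes back to Pogorelov \cite{Pog}. The transplantation of the optimal function is in the spirit of Bray and Neves \cite{BN}.

\begin{proposition}\label{prop:area}
Let $b=e^{2w}\gamma$ on $\Hy$, with $\|w\|_{C^{3,\alpha}}\leq\delta$. For each $y\in\Hy$ there is a positive $u_y\in H^1(\Hy)$ with $J(g_b,u_y)=Y_\Gamma$. If $\cY(b)\geq Y_\Gamma$, then $K\equiv-1$.
\end{proposition}

\begin{proof}
Let $r$ be the $b$-distance to $y$, let $B_r$ be the disc of radius $r$ about $y$, and set
\[
\varphi(r)=1+\frac{\operatorname{Area}(B_r)}{2\pi},\qquad u_y=\varphi^{-k/2}.
\]
The circle $\partial B_r$ has length $2\pi\varphi'$, and $2\pi\varphi''=2\pi-\int_{B_r}K$ by Gauss--Bonnet. Hence $1\leq\varphi''\leq2\varphi$ and $\varphi'\leq\sqrt2\,\varphi$. Since $k\geq2$, there are no boundary terms at infinity in what follows. Integrating over the surface, we find
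\[
\int u_y^p=\frac{2\pi}{k+1},\qquad \int u_y^2=\frac{2\pi}{k-1},\qquad
a\int|du_y|^2=2\pi k(k+1)\int_0^\infty\frac{\varphi'^3}{\varphi^{k+2}}\,dr .
\]
Two integrations by parts give
\[
2\int Ku_y^2=-4\pi\int_0^\infty\frac{\varphi'''}{\varphi^{k}}\,dr
=4\pi-2\pi k(k+1)\int_0^\infty\frac{\varphi'^3}{\varphi^{k+2}}\,dr .
\]
Thus $V(g_b,u_y)=V_\Gamma$ and $I(g_b,u_y)=2\pi(k+2)\Vol(X)=n(n-1)V_\Gamma$, so $J(g_b,u_y)=Y_\Gamma$.

If $\cY(b)\geq Y_\Gamma$, then $u_y$ is a minimizer and $v=\log\varphi$ solves \eqref{eq:v}. At $y$ we have $z=P_{u_y}=1$ and $\Delta v=2$. Therefore $K(y)=-1$.
\end{proof}

For $w=0$ the function $u_y$ is $(\cosh r)^{-k/2}$. The next statement is a form of Aubin's covering lemma, compare \cite{Aku}.

\begin{lemma}\label{lem:cover}
Let $b$ be admissible with $\cY(b)>0$, let $\tilde b$ be its lift to $\Hy$, and let $\tau\neq1$ be a deck transformation. For all $f\in H^1(\Hy)$,
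\begin{equation}\label{eq:cover}
\cY(b)\Bigl(\int_{X\times\Hy}f^2\bigl(f^2+(f\circ\tau)^2\bigr)^{\frac{p-2}2}\Bigr)^{2/p}\leq I(g_{\tilde b},f).
\end{equation}
In particular, $\cY(b)\leq\cY(\tilde b)$ and $\cY(b)<Y_\Gamma$.
\end{lemma}

\begin{proof}
By density we may take $f\in C_c^\infty$. Let $U^2$ be the sum of the squares of all translates of $f$. Then $U$ descends to a Lipschitz function on $\Sigma_j$, and \eqref{eq:split} gives $I(g_b,U)\leq I(g_{\tilde b},f)$. Unfolding gives $V(g_b,U)=\int_{X\times\Hy}f^2U^{p-2}$, and \eqref{eq:cover} follows. For the strict inequality take $f=u_y$.
\end{proof}

\subsection{The minimizers}

\begin{lemma}\label{lem:bounds}
There is a constant $C$, independent of $j$, such that if $b$ is admissible and $Y(g_b)>0$, every normalized minimizer $u$ for $Y(g_b)$ satisfies
\[
u\leq C,\qquad \|d\log u\|_{C^{2,\alpha}}\leq C .
\]
\end{lemma}

\begin{proof}
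Lemma~\ref{lem:cover} gives $V(g_b,u)\leq V_\Gamma<\Vol(\Sp^n)$. The metrics $g_b$ are uniformly bounded in $C^{3,\alpha}$ in charts of fixed size. If the first bound failed, rescaling at maximum points would give a positive solution of \eqref{eq:yamabe} on $\mathbb R^n$ with $\int u^p\leq V_\Gamma$. By \cite{CGS}, every positive solution on $\mathbb R^n$ comes from stereographic projection and has $\int u^p=\Vol(\Sp^n)$, a contradiction. So \eqref{eq:yamabe} is a linear equation for $u$ with bounded potential. The second bound follows from the Harnack inequality and Schauder estimates.
\end{proof}

\begin{proposition}\label{prop:sym}
Let $(b_j)$ be almost hyperbolic, and let $u_j$ be normalized minimizers for $Y(g_{b_j})$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every pointed limit of $(u_j)$ on $X\times\Hy$ is either $0$ or $(\cosh d(\cdot,y))^{-k/2}$ for some $y\in\Hy$.
\item For large $j$, $u_j$ is constant along $X$. In particular, $Y(g_{b_j})=\cY(b_j)$.
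\end{enumerate}
\end{proposition}

\begin{proof}
(i) A limit is a nonnegative solution of \eqref{eq:yamabe} in $L^p$. In polar coordinates $(r,\vartheta)$ on $\Hy$, the map
\[
(x,r,\vartheta)\longmapsto\Bigl(\frac{x}{\cosh r},\ \vartheta\tanh r\Bigr)\in\mathbb R^{k+1}\times\mathbb R^2
\]
is a conformal diffeomorphism from $\Sp^k\times\Hy$ to $\Sp^n\setminus\Sp^1$, with factor $\cosh^{-2}r$. The limit therefore corresponds to a $\Gamma$-invariant solution $\hat u\in L^p(\Sp^n)$ of \eqref{eq:yamabe} away from $\Sp^1$.

Cutting off a test function at distance $\varepsilon$ from $\Sp^1$ produces an error of at most
\[
C\|\hat u\|_{L^p}\,\varepsilon^{-2+\frac{(n-1)(n+2)}{2n}},
\]
and the exponent is positive for $n\geq4$. Thus $\hat u$ is a distributional solution on $\Sp^n$. It lies in $W^{2,2n/(n+2)}\subset H^1$, and is smooth by Trudinger's theorem \cite{Tru}. If $\hat u\not\equiv0$, Obata's theorem \cite{Obata} gives $\hat u^{-2/k}=c_0+\langle c,\cdot\rangle$ with $c_0^2-|c|^2=1$. Since $\Gamma$ fixes no nonzero vector of $\mathbb R^{k+1}$, we have $c\in\mathbb R^2$. Finally, $c_0\cosh r+\langle c,\vartheta\rangle\sinh r=\cosh d(\cdot,y)$ for some $y$.

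(ii) Write $u=u_j$ and $z=u^{p-2}$. Let $z_-$ be the minimum of $z$ on each fiber $X\times\{y\}$. Applying (i) with arbitrary base points gives $z\leq1+o(1)$ and $z-z_-=o(1)$, uniformly. Multiply \eqref{eq:yamabe} by $-\Delta_Xu$ and integrate:
\[
\int_M\Bigl(a(\Delta_Xu)^2+a|\nabla^\Sigma d_Xu|^2+S|d_Xu|^2\Bigr)=n(n-1)(p-1)\int_Mz|d_Xu|^2 .
\]
The fiber average $\bar u>0$ satisfies $(-a\Delta_\Sigma+S)\bar u\geq n(n-1)z_-\bar u$. Hence $-a\Delta_\Sigma+S\geq n(n-1)z_-$ as quadratic forms on $\Sigma$, and we apply this to the components of $d_Xu$. Since there is no nonzero $\Gamma$-invariant linear function, the first positive eigenvalue of $X$ is at least $2(k+1)=2n-2$. As $n(n-1)(p-2)=an$, we obtain
\[
a(2n-2)\int_M|d_Xu|^2\leq\bigl(an+o(1)\bigr)\int_M|d_Xu|^2 .
\]
Thus $d_Xu=0$ for large $j$.
\end{proof}

\begin{proposition}\label{prop:lower}
There are admissible metrics $b_j$ on $\Sigma_j$, for all large $j$, with $\cY(b_j)\to Y_\Gamma$.
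\end{proposition}

\begin{proof}
There are hyperbolic metrics $\gamma_j$ on $\Sigma_j$ with $\sys\gamma_j\to\infty$, see \cite[Theorem~1.1]{KS}. For a small constant $\varepsilon>0$, the metric $g_X+e^{2\varepsilon}\gamma_j$ has constant scalar curvature $S_\varepsilon=k(k-1)-2e^{-2\varepsilon}>0$. Choose normalized minimizers $u_{\varepsilon,j}$. By \eqref{eq:yamabe}, $n(n-1)\max u_{\varepsilon,j}^{p-2}\geq S_\varepsilon$.

For fixed $\varepsilon$, any limit $u$ based at maximum points is thus a nonzero solution. It lies in $H^1$, because $I\leq n(n-1)V_\Gamma$ along the sequence and $S_\varepsilon>0$. The bottom of the spectrum of $\Hy$ is $1/4$, so testing the equation with $u$ gives
\[
\tfrac a4e^{-2\varepsilon}\int u^2\leq n(n-1)(\max u)^{p-2}\int u^2 .
\]
Hence $\liminf_j\max u_{\varepsilon,j}\geq c>0$, with $c$ independent of $\varepsilon$. Choose $\varepsilon_j\to0$ so slowly that $\max u_{\varepsilon_j,j}\geq c/2$.

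The sequence $b_j=e^{2\varepsilon_j}\gamma_j$ is almost hyperbolic. Proposition~\ref{prop:sym}(i) and Fatou's lemma give $\liminf V(g_{b_j},u_{\varepsilon_j,j})\geq V_\Gamma$, that is, $\liminf Y(g_{b_j})\geq Y_\Gamma$. We conclude by Lemma~\ref{lem:cover}.
\end{proof}

\subsection{A gradient estimate}

Given an almost hyperbolic sequence and large $j$, let $\cM_j$ be the set of normalized minimizers for $Y(g_{b_j})$. These are functions on $\Sigma_j$, and they are also the normalized minimizers for $\cY(b_j)$. The following estimate is of the type introduced by Cheng and Yau \cite{CY} and by Modica \cite{Mod}.

\begin{proposition}\label{prop:P}
Let $(b_j)$ be almost hyperbolic.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $P_u\leq1+o(1)$ on $\Sigma_j$, uniformly for $u\in\cM_j$.
\item For every $\eta>0$ there is $\theta>0$ such that, for large $j$, if $u\in\cM_j$ and $P_u(y)\geq1-\theta$, then $|E_u|\leq\eta$ over the disc of radius $1/\eta$ about $y$.
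\end{enumerate}
\end{proposition}

\begin{proof}
Take $u_j\in\cM_j$ and $y_j\in\Sigma_j$. By Lemma~\ref{lem:bounds}, a subsequence of $(v_j-v_j(y_j),z_j)$, based at $y_j$, converges in $C^3_{\rm loc}(\Hy)$ to a pair $(v,z)$ with $z\geq0$. With $\omega=|dv|^2+z-1$, this pair satisfies
\[
dz=-2z\,dv,\qquad \Delta v=\tfrac k2\omega+1+z,
\]
and is therefore smooth. Put $N=\nabla^2v+dv\otimes dv-\gamma$. Then
\[
\tr N=\tfrac n2\omega,\qquad \tfrac12d\omega=N(\nabla v,\cdot)-\omega\,dv .
\]
The Bochner formula gives
\[
\tfrac12\Delta\omega-\tfrac k2\langle dv,d\omega\rangle=|\nabla^2v|^2-|dv|^2-z\Delta v .
\]
Substituting $\nabla^2v=N+\gamma-dv\otimes dv$ and $z=1+\omega-|dv|^2$, we obtain
\begin{equation}\label{eq:bochner}
\tfrac12\Delta\omega-\bigl(\tfrac k2-1\bigr)\langle dv,d\omega\rangle=|N|^2+\omega\bigl(k-1-\tfrac k2z-\omega\bigr).
\end{equation}

(i) If the claim fails, choose $y_j$ to maximize $P_{u_j}$. Then in some limit $\omega$ attains a positive maximum. Since $|N|^2\geq n^2\omega^2/8$, the right side of \eqref{eq:bochner} is at least
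\[
\omega\Bigl(\frac{n(n-4)}8\,\omega+\frac{k-2}2+\frac k2|dv|^2\Bigr),
\]
which is nonnegative where $\omega>0$. By the strong maximum principle $\omega$ is a positive constant, and then $dv\equiv0$. This gives $\tr N=-2$, which contradicts $\tr N=n\omega/2$.

(ii) If the claim fails, we can choose $u_j$ and $y_j$ along a subsequence so that $P_{u_j}(y_j)\to1$, while $|E_{u_j}|>\eta$ somewhere within distance $1/\eta$ of $y_j$. In the limit $\omega\leq0$, and $\omega$ vanishes at a point. The strong maximum principle and \eqref{eq:bochner} give $\omega\equiv0$ and $N\equiv0$. On the other hand, by \eqref{eq:E},
\[
E_{u_j}=\bigl(k(\nabla^2v_j+dv_j\otimes dv_j-b_j)+(K_j+1)b_j\bigr)^0 .
\]
So $E_{u_j}\to0$ on compact sets, a contradiction.
\end{proof}

\section{Maximization among product metrics}\label{sec:max}

\subsection{Conformal variations of the surface}

We record two facts on a fixed closed surface $\Sigma$. First, the embedding $H^1(\Sigma)\subset L^p$ is compact. Hence, if $b_i\to b$ in $C^{2,\alpha}$ and $\cY(b)>0$, then normalized minimizers for $\cY(b_i)$ exist for large $i$, and a subsequence converges in $C^2$ to a normalized minimizer for $\cY(b)$.

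Second, for functions $q$ and $u$ on $\Sigma$,
\begin{align*}
I(g_{e^{2q}b},u)&=\int_M\bigl(a|du|^2+2Ku^2-2q\Delta(u^2)+k(k-1)e^{2q}u^2\bigr)\,dv_{g_b},\\
V(g_{e^{2q}b},u)&=\int_Me^{2q}u^p\,dv_{g_b}.
\end{align*}
Suppose that $b_i\to b$, $u_i\to u$ and $q_i\to0$ in $C^2$, where $u>0$ solves \eqref{eq:yamabe} for $g_b$. Differentiating these formulas along $tq_i$, we obtain
\begin{equation}\label{eq:expand}
J(g_{e^{2q_i}b_i},u_i)-J(g_{b_i},u_i)=V(g_b,u)^{-2/p}\int_MG_u\,q_i+o\Bigl(\int_M|q_i|\Bigr),
\end{equation}
with $G_u=-2\Delta(u^2)+2k(k-1)u^2-2k(k+1)u^p$. By \eqref{eq:v},
\begin{equation}\label{eq:G}
G_u=u^2\Bigl(k^2(1-P_u)-\frac{2k}{k+1}(K+1)\Bigr).
\end{equation}

\subsection{Existence of an interior maximum}

\begin{theorem}\label{thm:base}
For large $j$, the maximum of $\cY$ over admissible metrics on $\Sigma_j$ is attained at a smooth metric $b_j$. The sequence $(b_j)$ is almost hyperbolic and $\cY(b_j)\to Y_\Gamma$. Moreover, $b_j$ is a local maximum of $\cY$ among all metrics on $\Sigma_j$ in the $C^{5,\alpha}$-topology.
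\end{theorem}

\begin{proof}
By Mumford's theorem \cite{Mum}, the hyperbolic metrics on $\Sigma_j$ with systole at least $1$ form a compact set modulo diffeomorphisms. The admissible metrics are therefore compact in $C^3$ modulo diffeomorphisms. Being an infimum of continuous functionals, $\cY$ is upper semicontinuous, so it has a maximizer $b_j=e^{2w_j}\gamma_j$. Lemma~\ref{lem:cover} and Proposition~\ref{prop:lower} give $\cY(b_j)\to Y_\Gamma$. The first eigenfunction of the conformal Laplacian of $g_{b_j}$ is constant along $X$, so $\cY(b_j)>0$ implies $Y(g_{b_j})>0$. We must show that neither constraint is active.

\smallskip\noindent\emph{Step 1. The sequence is almost hyperbolic.}
Lift $b_j$ to $\Hy$, with arbitrary base points. Any $C^3_{\rm loc}$ limit $b_\infty$ satisfies $\cY(b_\infty)\geq Y_\Gamma$, by Lemma~\ref{lem:cover} applied to compactly supported functions. By Proposition~\ref{prop:area} its curvature is $-1$. Hence $K_j\to-1$ uniformly. Evaluating \eqref{eq:K} at the extrema of $w_j$ gives $w_j\to0$ in $C^0$, and thus in $C^3$ by interpolation.

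Suppose that $\sys\gamma_j$ is bounded along a subsequence. With base points on shortest closed geodesics, the corresponding deck transformations subconverge to an isometry $\tau$ of $\Hy$. Pass to the limit in \eqref{eq:cover} for $f\in C_c^\infty$, and then use density. We find that \eqref{eq:cover} holds for the hyperbolic metric and all $f\in H^1(\Hy)$, with $Y_\Gamma$ in place of $\cY(b)$. This is false for $f=u_y$. So $\sys\gamma_j\to\infty$.

\smallskip\noindent\emph{Step 2. A variational inequality.}
We argue by separation, as in \cite{Nad,Macbeth}. Drop the index $j$ from $b$, $w$ and $\gamma$. Let $\|w'\|_{C^{3,\alpha}}\leq\delta$ and $q=w'-w$. For $t\in[0,1]$ the metric $e^{2tq}b$ is admissible. If $u_t$ minimizes $\cY(e^{2tq}b)$, then
\[
0\geq\cY(e^{2tq}b)-\cY(b)\geq J(g_{e^{2tq}b},u_t)-J(g_b,u_t).
\]
Letting $t\downarrow0$ and using \eqref{eq:expand}, we find $u\in\cM_j$ with $\int_MG_uq\leq0$.

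The set $\cM_j$ is compact in $C^2$. As $w'$ varies, the functions $u\mapsto\int_MG_u(w'-w)$ form a convex subset of $C(\cM_j)$, and we have just seen that it misses the open cone of positive functions. The Hahn--Banach theorem gives a probability measure $\mu$ on $\cM_j$ whose integral against each of them is nonpositive. Put
\[
U^2=\int u^2\,d\mu,\qquad \bar P=U^{-2}\int u^2P_u\,d\mu .
\]
In the notation \eqref{eq:Upsi},
\[
\bar P=\frac4{k^2}\bigl(|d\log U|^2+|d\psi|^2\bigr)+U^{-2}\int u^p\,d\mu .
\]
By Lemma~\ref{lem:bounds}, the $C^{2,\alpha}$ norms of $u^2$ and $u^2P_u$ on any unit disc are at most $C$ times the minimum of $u^2$ on that disc. Integrating in $\mu$, we get
\[
|d\log U|_\gamma\leq C_0,\qquad \|\bar P\|_{C^{2,\alpha}}\leq C_0,
\]
with $C_0$ independent of $j$ and $\mu$. By \eqref{eq:K} and \eqref{eq:G}, the defining property of $\mu$ reads
\begin{equation}\label{eq:VI}
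\int_{\Sigma_j}U^2(\Delta_\gamma w+\Phi)(w'-w)\,dv_\gamma\leq0\qquad\text{whenever }\|w'\|_{C^{3,\alpha}}\leq\delta,
\end{equation}
where
\[
\Phi=1-e^{2w}+\tfrac{k(k+1)}2\,e^{2w}(1-\bar P).
\]
The function $\Phi$ is bounded in $C^{2,\alpha}$ independently of $j$.

\smallskip\noindent\emph{Step 3. The Euler--Lagrange equation.}
Let $F\in C^2$, $\lambda\geq1$ and $f=(\lambda-\Delta_\gamma)^{-1}F$. Then $\Delta_\gamma f=(\lambda-\Delta_\gamma)^{-1}\Delta_\gamma F$, and the maximum principle gives
\[
|f|+|\Delta_\gamma f|\leq C\lambda^{-1}\|F\|_{C^2},\qquad |\Delta_\gamma^2f|\leq C\|F\|_{C^2}.
\]
By elliptic estimates, $\|f\|_{C^{3,\alpha'}}\leq C\|F\|_{C^2}$ for a fixed $\alpha'\in(\alpha,1)$. By interpolation, $\|f\|_{C^{3,\alpha}}\leq\epsilon(\lambda)\|F\|_{C^2}$, where $\epsilon(\lambda)\to0$ as $\lambda\to\infty$, independently of the surface.

Fix $\lambda>C_0^2$ such that $\epsilon(\lambda)(1+\|\Phi\|_{C^2})\leq\delta$ for all large $j$. For large $j$ we also have $\lambda\|w\|_{C^2}\leq1$. Hence
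\[
w'=(\lambda-\Delta_\gamma)^{-1}(\lambda w+\Phi)
\]
is allowed in \eqref{eq:VI}. The difference $q=w'-w$ satisfies $(\lambda-\Delta_\gamma)q=\Delta_\gamma w+\Phi$, so
\[
0\geq\int_{\Sigma_j}U^2\bigl(\lambda q^2+|dq|^2+2q\langle dq,d\log U\rangle\bigr)\,dv_\gamma\geq(\lambda-C_0^2)\int_{\Sigma_j}U^2q^2\,dv_\gamma .
\]
Therefore $q=0$, that is,
\begin{equation}\label{eq:EL}
\Delta_\gamma w+\Phi=0 .
\end{equation}

\smallskip\noindent\emph{Step 4. Conclusion.}
If $w\in C^{l,\alpha}$ with $l\geq3$, then $\cM_j$ is bounded in $C^{l,\alpha}$, so $\Phi\in C^{l-1,\alpha}$, and $w\in C^{l+1,\alpha}$ by \eqref{eq:EL}. Thus $b_j$ is smooth. Equation \eqref{eq:EL} also bounds $w_j$ in $C^{4,\alpha}$ independently of $j$, so $\|w_j\|_{C^4}\to0$.

Now fix a large $j$. Any metric $\hat b$ on $\Sigma_j$ can be written as $e^{2\hat w}\hat\gamma$ with $\hat\gamma$ hyperbolic, where $\Delta_{\hat b}\hat w+K_{\hat b}+e^{-2\hat w}=0$. The linearization of this equation is invertible, so $(\hat w,\hat\gamma)\to(w_j,\gamma_j)$ in $C^{5,\alpha}$ as $\hat b\to b_j$ in $C^{5,\alpha}$. Every metric close to $b_j$ is therefore isometric to an admissible one, and satisfies $\cY(\hat b)\leq\cY(b_j)$.
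\end{proof}

\section{The second variation in the other directions}\label{sec:second}

Let $b_j$ be given by Theorem~\ref{thm:base}, and write $g=g_{b_j}$ on $M=X\times\Sigma_j$. In this section $j$ is large, and the positive constants $c$ and $C$ do not depend on $j$ or on $u\in\cM_j$. For a tensor $h$ we put
\[
|h|_l^2=\sum_{i\leq l}|\nabla^ih|^2,\qquad \|h\|_{l,u}^2=\int_Mu^2|h|_l^2 .
\]

\subsection{Light and massive tensors}

We borrow a decomposition, and its name, from Kaluza--Klein theory. Let $\mathfrak k$ be the space of Killing fields of $X$. A vector field on $M$ is \emph{light} if it is the sum of a vector field on $\Sigma_j$ and a map $\Sigma_j\to\mathfrak k$. A symmetric two-tensor $h$ has diagonal blocks $h_X$, $h_\Sigma$ and a mixed block $B:T\Sigma_j\to TX$, with
\[
|h|^2=|h_X|^2+2|B|^2+|h_\Sigma|^2 .
\]
It is \emph{light} if $h_X$ is $g_X$ times a function on $\Sigma_j$, $B$ is a $\mathfrak k$-valued one-form on $\Sigma_j$, and $h_\Sigma$ is pulled back from $\Sigma_j$. A vector field or tensor is \emph{massive} if, on every fiber $X\times\{y\}$, it is $L^2$-orthogonal to all light ones.

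The following operations send light objects to light objects: multiplication by a function on $\Sigma_j$, taking the trace-free part, $\xi\mapsto\Lie_\xi g$, and the divergence of two-tensors. By duality they send massive objects to massive objects. In particular, this holds for $\cL$ and $\dive_u$.

\begin{lemma}\label{lem:coercive}
For $u\in\cM_j$ and massive trace-free $h$,
\[
\cH_u(h,0)\leq-c\|h\|_{1,u}^2+\|\dive_uh\|_{0,u}^2 .
\]
\end{lemma}

\begin{proof}
We work on one fiber. For functions $f$ of mean zero, and one-forms $\beta$ orthogonal to $\mathfrak k$,
\begin{equation}\label{eq:gaps}
\int_X|df|^2\geq2(k+1)\int_Xf^2,\qquad \int_X|\nabla\beta|^2\geq(k+3)\int_X|\beta|^2 .
\end{equation}
Indeed, the Hodge Laplacian of $\Sp^k$ has eigenvalues $l(l+k-1)$ on exact one-forms and $(l+1)(l+k-2)$ on coexact ones, for $l\geq1$, see \cite{IT}. For $l=1$ the exact eigenforms are not $\Gamma$-invariant and the coexact ones are Killing. The other eigenvalues are at least $2(k+1)$, and $\Ric_X=(k-1)g_X$.

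On the product we have
\[
\mathring R(h,h)=(\tr h_X)^2-|h_X|^2+K\bigl((\tr h_\Sigma)^2-|h_\Sigma|^2\bigr).
\]
Choose an orthonormal basis $e_1,e_2$ of $T_y\Sigma_j$ with $\nabla v$ parallel to $e_1$. We know that $K=-1+o(1)$ and, by Proposition~\ref{prop:P}(i), that $|dv|^2\leq1+o(1)$. Up to an error $o(1)\int_X|h|^2$, we now bound the contribution of each block to
\[
Q=\int_X\Bigl(-\tfrac12|\nabla^Xh|^2+\mathring R(h,h)+k|h(\nabla v)|^2\Bigr).
\]

Write $h_X=fg_X+h_X'$ with $h_X'$ trace-free on $X$. Then $f$ has mean zero, and by \eqref{eq:gaps} this block contributes at most
\[
\int_X\Bigl(\bigl(-k(k+1)+k^2-k\bigr)f^2-|h_X'|^2\Bigr)\leq-\int_X|h_X|^2 .
\]
The mixed block contributes at most
\[
\int_X\bigl(-(k+3)|B|^2+k|Be_1|^2\bigr)\leq-3\int_X|B|^2 .
\]
The block $h_\Sigma$ contributes at most the integral of
\[
-k|h_\Sigma|^2-(\tr h_\Sigma)^2+k|h_\Sigma e_1|^2=-k(h_{12}^2+h_{22}^2)-(h_{11}+h_{22})^2\leq-\tfrac12|h_\Sigma|^2 .
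\]
Thus $Q\leq-\frac14\int_X|h|^2$ for large $j$. We also have $Q\leq\int_X(-\frac12|\nabla^Xh|^2+C|h|^2)$. A convex combination of the two bounds gives $Q\leq-c\int_X(|\nabla^Xh|^2+|h|^2)$, and \eqref{eq:second} completes the proof.
\end{proof}

\subsection{Two gauges}

The condition $\dive_uh=0$ depends on $u$. In Section~\ref{sec:proof} the gauge has to be fixed before we know which minimizer is relevant, so we need a second gauge that does not depend on $u$.

\begin{lemma}\label{lem:T}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is a linear operator $T$ from massive trace-free tensors to massive vector fields such that $T\cL\xi=\xi$ for massive $\xi$, and $\|Th\|_{2,u}\leq C\|h\|_{1,u}$ for all $u\in\cM_j$.
\item For $u\in\cM_j$ and massive trace-free $h$, there is a unique massive $\xi$ with $\dive_u(h-\cL\xi)=0$. It satisfies $\|\xi\|_{2,u}\leq C\|h\|_{1,u}$.
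\end{enumerate}
Both $T$ and $h\mapsto\xi$ are bounded from $C^{l,\alpha}$ to $C^{l+1,\alpha}$ for $l\geq1$.
\end{lemma}

\begin{proof}
Cover $\Sigma_j$ by discs $D_m'$ of $\gamma_j$-radius $1/5$, such that the concentric discs $D_m$ of radius $2/5$ have bounded overlap. We can arrange that there is a partition of unity $(\chi_m)$ subordinate to $(D'_m)$ with uniformly bounded derivatives. We claim that for massive $\xi$,
\begin{equation}\label{eq:korn}
\|\xi\|_{H^1(X\times D_m)}\leq C\|\cL\xi\|_{L^2(X\times D_m)} .
\end{equation}
Since $w_j\to0$ in $C^3$, it suffices to prove this for the hyperbolic metric on the disc.

In dimension at least three, the inequality $\|\xi\|_{H^1}\leq C(\|\cL\xi\|_{L^2}+\|\xi\|_{L^2})$ holds on bounded Lipschitz domains of Euclidean space, without boundary conditions \cite{Dain}. By localization it holds on $X\times D_m$. By Rellich's theorem, it remains to check that a massive $\xi$ with $\cL\xi=0$ vanishes. Its component tangent to $X$ is conformal Killing on each fiber. The conformal Killing fields of $\Sp^k$ are sums of Killing fields and gradients of linear functions, so those of $X$ are Killing. This component is therefore zero. The mixed block of $\cL\xi=0$ now says that the other component is constant along $X$, so it is zero as well. This proves \eqref{eq:korn}.

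(i) Let $T_mh$ minimize $\|h-\cL\xi\|_{L^2(X\times D_m)}$ over massive $\xi\in H^1(X\times D_m)$. Then $\dive(h-\cL T_mh)=0$ in the interior: this holds against massive test fields by minimality, and against light ones by orthogonality. The operator $\dive\cL$ is elliptic, so \eqref{eq:korn} and interior estimates give
\[
\|T_mh\|_{H^2(X\times D_m')}\leq C\|h\|_{H^1(X\times D_m)} .
\]
Set $T=\sum_m\chi_mT_m$. Since $T_m\cL\xi=\xi$ on $X\times D_m$, we have $T\cL\xi=\xi$. By Lemma~\ref{lem:bounds}, $u$ is comparable to a constant on each $D_m$, and the weighted bound follows by summation.

(ii) Summing \eqref{eq:korn} in the same way gives $\|\xi\|_{1,u}\leq C\|\cL\xi\|_{0,u}$ for massive $\xi$. Hence $\|h-\cL\xi\|_{0,u}$ has a unique massive minimizer. As above, it solves the equation, and $\|\xi\|_{1,u}\leq C\|h\|_{0,u}$. Summing interior elliptic estimates gives the bound on second derivatives.

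The last assertion follows from Schauder estimates.
\end{proof}

\subsection{The main estimate}

We now compare the two gauges. Where $P_u$ is close to $1$, the metric $g_u$ is almost Einstein and changing the gauge costs little. Where $P_u$ is not close to $1$, the function $G_u$ is positive and bounds the error.

\begin{proposition}\label{prop:main}
There is $\Lambda>0$ such that the following holds for large $j$. For each $u\in\cM_j$ there is a linear map $h\mapsto\zeta$ from massive trace-free tensors to functions of mean zero on each fiber, bounded from $H^1$ to $H^1$ and from $C^{1,\alpha}$ to $C^1$, such that
\[
\cH_u(h,\zeta)\leq-c\|h\|_{1,u}^2+\Lambda\int_MG_u|h|_1^2\qquad\text{whenever }Th=0 .
\]
\end{proposition}

\begin{proof}
Let $\eta>0$ be small; the constants $c$ and $C$ below do not depend on it. Take $\theta$ from Proposition~\ref{prop:P}(ii) and let $Z=\{P_u\geq1-\theta\}$. By mollifying a function of the distance to $Z$, we find a smooth $\chi:\Sigma_j\to[0,1]$ such that
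\[
\chi=1\text{ on }Z,\qquad |E_u|\leq\eta\text{ on }\operatorname{supp}\chi,\qquad |d\chi|+|\nabla^2\chi|\leq C\eta .
\]
If $Z$ is empty, take $\chi=0$. Let $\xi$ be given by Lemma~\ref{lem:T}(ii), and set
\[
h'=h-\cL(\chi\xi),\qquad \zeta=\rho_u(\chi\xi).
\]
Since $\chi\xi$ is massive, $h'$ is massive and $\zeta$ has mean zero on each fiber. The bounds on $\zeta$ follow from Lemma~\ref{lem:T}.

We have $(h,\zeta)-(h',0)=(\cL(\chi\xi),\rho_u(\chi\xi))$. By Lemmas~\ref{lem:gauge} and~\ref{lem:T}(ii),
\[
\cH_u(h,\zeta)-\cH_u(h',0)=\cH_u\bigl[(h+h',\zeta),(\cL(\chi\xi),\rho_u(\chi\xi))\bigr]\leq C\eta\|h\|_{1,u}^2 .
\]
Next, $\dive_uh'=(1-\chi)\dive_uh+O(\eta|\xi|_1)$, so
\[
\|\dive_uh'\|_{0,u}^2\leq C\int_{\{P_u<1-\theta\}}u^2|h|_1^2+C\eta^2\|h\|_{1,u}^2 .
\]
Finally, if $Th=0$ then $Th'=-\chi\xi$. Thus $h=h'-\cL Th'$, and $\|h\|_{1,u}\leq C\|h'\|_{1,u}$. Applying Lemma~\ref{lem:coercive} to $h'$, we obtain
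\[
\cH_u(h,\zeta)\leq-(c-C\eta)\|h\|_{1,u}^2+C\int_{\{P_u<1-\theta\}}u^2|h|_1^2 .
\]
Fix $\eta$ with $C\eta\leq c/2$, which also fixes $\theta$. By \eqref{eq:G} and Proposition~\ref{prop:P}(i),
\[
G_u\geq u^2\bigl(k^2\theta\,\mathbf 1_{\{P_u<1-\theta\}}-o(1)\bigr)\qquad\text{as }j\to\infty,
\]
uniformly in $u$. The claim follows for large $j$, with $\Lambda=C/(k^2\theta)$ and a smaller $c$.
\end{proof}

\section{Proof of the main result and consequences}\label{sec:proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $b_j$ be given by Theorem~\ref{thm:base}. By Proposition~\ref{prop:sym}, $Y(g_j)=\cY(b_j)$ for large $j$. Assertion (ii) thus follows from Theorem~\ref{thm:base} and Lemma~\ref{lem:cover}. An Einstein metric conformal to $g_j$ would have positive Ricci curvature. This is impossible by Myers' theorem, since $\pi_1(X\times\Sigma_j)$ is infinite, and (iii) follows.

To prove (i), fix a large $j$ and write $\Sigma$, $b$, $g$ for $\Sigma_j$, $b_j$, $g_j$. From now on constants may depend on $j$. Suppose that there are metrics $\tilde g_i\to g$ in $C^\infty$ with $Y(\tilde g_i)>Y(g)$.

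\smallskip\noindent\emph{Step 1. A normal form.}
Let $\beta$ be a symmetric two-tensor on $\Sigma$, let $A$ be a $\mathfrak k$-valued one-form on $\Sigma$, and let $h$ be massive and trace-free. Define an automorphism $\Theta$ of $TM=TX\oplus T\Sigma$ and a metric $\cG$ by
\[
\Theta(\dot x,\dot y)=\bigl(\dot x+A(\dot y),\,e^{\beta/2}\dot y\bigr),\qquad
\cG(\beta,A,h)=g(e^h\Theta\cdot,\Theta\cdot).
\]
Every symmetric two-tensor on $M$ is uniquely the sum of a tensor $\phi g$, a tensor $\beta$, a mixed tensor $A$ and a tensor $h$ as above. By the inverse function theorem, $(\phi,\beta,A,h)\mapsto e^\phi\cG(\beta,A,h)$ is a chart for the $C^{6,\alpha}$ metrics near $g$.

For a small massive vector field $\xi\in C^{7,\alpha}$ and a metric $\tilde g$ close to $g$ in $C^9$, let $h(\xi,\tilde g)$ be the last coordinate of $(\exp\xi)^*\tilde g$ in this chart. The map $(\xi,\tilde g)\mapsto Th(\xi,\tilde g)\in C^{7,\alpha}$ is of class $C^1$. Its derivative in $\xi$ at $(0,g)$ is $T\cL=\operatorname{id}$. By the implicit function theorem, for large $i$ a pull-back of $\tilde g_i$ is conformal to $\cG(\beta_i,A_i,h_i)$, where
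\[
Th_i=0,\qquad (\beta_i,A_i,h_i)\to0\quad\text{in }C^{6,\alpha}.
\]

\smallskip\noindent\emph{Step 2. The test function.}
Define on $\Sigma$
\[
b_i'=be^{\beta_i},\qquad q_i=\frac{\Lambda}{2\Vol(X)}\int_X|h_i|_1^2,\qquad \hat b_i=e^{2q_i}b_i' .
\]
Then $\hat b_i\to b$ in $C^{5,\alpha}$, so $\cY(\hat b_i)\leq\cY(b)=Y(g)$ for large $i$, by Theorem~\ref{thm:base}. Let $u_i$ be a normalized minimizer for $\cY(\hat b_i)$. After passing to a subsequence, $u_i\to u\in\cM_j$ in $C^2$. Write $V=V(g,u)$. By \eqref{eq:expand},
\begin{equation}\label{eq:gain}
J(g_{b_i'},u_i)\leq Y(g)-\frac\Lambda2V^{-2/p}\int_MG_u|h_i|_1^2+o\bigl(\|h_i\|_{H^1}^2\bigr).
\end{equation}
Let $\zeta_i$ be associated with $u$ and $h_i$ by Proposition~\ref{prop:main}, and set
\[
f_i(t)=J\bigl(\cG(\beta_i,A_i,th_i),\,u_i(1+t\zeta_i)\bigr),\qquad t\in[0,1].
\]
Then $\zeta_i\to0$ in $C^1$, and $Y(\tilde g_i)\leq f_i(1)$.

\smallskip\noindent\emph{Step 3. The terms of order zero and one.}
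For the metric $g_i'=\cG(\beta_i,A_i,0)$, the projection onto $(\Sigma,b_i')$ is a Riemannian submersion. Its fibers are isometric to $X$, and they are totally geodesic because $A_i$ takes values in $\mathfrak k$. The volume element of $g_i'$ is that of $g_{b_i'}$. Let $\Omega_i:\Sigma\to\mathfrak k$ be the curvature of $A_i$, that is, the vertical part of the bracket of the horizontal lifts of an oriented orthonormal frame. O'Neill's formulas \cite[9.36--9.37]{Besse} give
\begin{equation}\label{eq:oneill}
S_{g_i'}=S_{g_{b_i'}}-\tfrac12|\Omega_i|^2 .
\end{equation}
Consequently $f_i(0)\leq J(g_{b_i'},u_i)-c\int_M|\Omega_i|^2$.

By the same formulas, the vertical and horizontal blocks of $\Ric_{g_i'}$ agree with those of the product up to $O(|\Omega_i|^2)$. Its mixed block is a multiple of the covariant divergence of the curvature form, which is $\mathfrak k$-valued. The Hessian of a function on $\Sigma$ has vertical block zero and horizontal block pulled back from $\Sigma$, and its mixed block takes values in multiples of $\Omega_i$. Hence the tensor \eqref{eq:E} for $(g_i',u_i)$, transported by the isometry $\Theta:(TM,g_i')\to(TM,g)$, is light up to $O(|\Omega_i|^2)$. Since $h_i$ is massive, \eqref{eq:first} shows that its contribution to $f_i'(0)$ is $O(\int_M|\Omega_i|^2|h_i|)$.

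The function $\Delta_{g_i'}u_i$ is constant on the fibers, and $\zeta_i$ has mean zero on them. By \eqref{eq:oneill}, the contribution of $\zeta_i$ to $f_i'(0)$ is $O(\int_M|\Omega_i|^2|\zeta_i|)$. As $h_i$ and $\zeta_i$ tend to zero uniformly, for large $i$ we have
\begin{equation}\label{eq:low}
f_i(0)+f_i'(0)\leq J(g_{b_i'},u_i).
\end{equation}

\smallskip\noindent\emph{Step 4. The term of order two.}
After one integration by parts, $I$ is the integral of a smooth function of the metric, the test function and their first covariant derivatives with respect to $g$. Since $(\beta_i,A_i,h_i,\zeta_i)\to0$ and $u_i\to u$ in $C^1$, and $\|\zeta_i\|_{H^1}\leq C\|h_i\|_{H^1}$, it follows that
\[
f_i''(t)=V^{-2/p}\,\cH_u(h_i,\zeta_i)+o\bigl(\|h_i\|_{H^1}^2\bigr)
\]
uniformly for $t\in[0,1]$. Combining Taylor's formula with \eqref{eq:gain}, \eqref{eq:low} and Proposition~\ref{prop:main}, we obtain
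\begin{align*}
Y(\tilde g_i)&\leq Y(g)+\tfrac12V^{-2/p}\Bigl(\cH_u(h_i,\zeta_i)-\Lambda\int_MG_u|h_i|_1^2\Bigr)+o\bigl(\|h_i\|_{H^1}^2\bigr)\\
&\leq Y(g)-\bigl(c-o(1)\bigr)\|h_i\|_{H^1}^2 .
\end{align*}
For large $i$ this contradicts $Y(\tilde g_i)>Y(g)$, and Theorem~\ref{thm:main} is proved. \qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:question}]
By conformal invariance, every metric conformal to $g_j$ is a local maximum of $Y$. The scalar curvature of a Yamabe metric of unit volume is its Yamabe constant. So every such metric in the class of $g_j$ satisfies the hypothesis of the question, and none is Einstein.

For $n=4$, the manifold $\mathbb{RP}^2\times\Sigma_j$ has Euler characteristic $2-2j<0$. By Berger's theorem \cite[6.32]{Besse}, a closed Einstein four-manifold has nonnegative Euler characteristic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:balance}]
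This is Macbeth's argument, which needs only local maximality. Let $h$ be smooth and trace-free. Since $Y(g_j)<Y(\Sp^n)$, normalized minimizers for $Y(g_je^{th})$ subconverge as $t\downarrow0$ to an element of $\cM_j$, see \cite[Section~2]{Macbeth}. As in Step~2 of the proof of Theorem~\ref{thm:base}, formula \eqref{eq:first} shows that the function
\[
u\longmapsto-\int_Mu^2\langle E_u,h\rangle
\]
is not everywhere positive on $\cM_j$. These functions form a linear space, so some probability measure $\mu$ annihilates all of them. This is \eqref{eq:balance}, and \eqref{eq:HE} follows by Section~\ref{sec:var}.

If $\psi$ were constant, the functions in the support of $\mu$ would be proportional, and hence equal by normalization. Then \eqref{eq:balance} would give $E_u=0$, contrary to Theorem~\ref{thm:main}(iii).
\end{proof}

\end{document}
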